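\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbf E}
\newcommand{\Prob}{\mathbf P}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\bh}{\mathbf h}
\newcommand{\CK}{\mathcal K}
\newcommand{\CE}{\mathcal E}
\newcommand{\CQ}{\mathcal Q}
\newcommand{\CV}{\mathcal V}

\title{An Edgeworth expansion to all orders for the KPZ equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Hairer and Shen proved that a weakly asymmetric growth equation, driven by a non-Gaussian field with finite range of dependence, converges to the Hopf--Cole solution of the KPZ equation. We show that, for smooth initial data, its finite-dimensional distributions have a complete asymptotic expansion in powers of $\sqrt\eps$ and $\log\eps$. If the field is a local function of independent variables, the expansion holds to all orders for the joint distribution functions, without any Cram\'er condition. We identify the first correction and deduce a Berry--Esseen bound of the optimal order $\sqrt\eps$.
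\end{abstract}

\tableofcontents

\section{Introduction}

Weakly asymmetric interfaces in one dimension are expected to be described by the KPZ equation
\begin{equation}\label{e:KPZ}
\partial_th=\partial_x^2h+\lambda(\partial_xh)^2+\xi .
\end{equation}
We take $x\in S^1=\R/\mathbb Z$ and $\lambda\neq0$, and $\xi$ is space-time white noise. The Hopf--Cole solution is $h=\lambda^{-1}\log Z$, where $Z$ is the It\^o solution of $dZ=\partial_x^2Z\,dt+\lambda Z\,dW$. Convergence to it is known for exclusion processes \cite{BG}, directed polymers \cite{AKQ,DZ} and continuous growth models with Gaussian forcing \cite{HQ,HX}.

For forcing that is neither Gaussian nor white in time, the basic result is the central limit theorem of Hairer and Shen \cite[Thm~1.3]{HS}. They consider
\begin{equation}\label{e:model}
\partial_t\tilde h_\eps=\partial_x^2\tilde h_\eps+\lambda(\partial_x\tilde h_\eps)^2+\zeta_\eps,
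\qquad \zeta_\eps(t,x)=\eps^{-3/2}\zeta^{(\eps)}(t/\eps^2,x/\eps),
\end{equation}
where $\zeta^{(\eps)}$ is a periodic version of a stationary field $\zeta$. They show that, for suitable velocities,
\begin{equation}\label{e:frame}
h_\eps(t,x)=\tilde h_\eps(t,x-v_ht)-v_v^{(\eps)}t
\end{equation}
converges in law to the Hopf--Cole solution. The theorem has since been extended to other equations and nonlinearities \cite{CS,CH,KWX}. Related statements have been proved by probabilistic methods \cite{GT,Par}.

These works do not determine the error in law. The sharpest quantitative result known to us is due to Gerencs\'er, Hsu and Steele \cite{GHS}. They show that, for mollified Gaussian white noise, the pathwise error is exactly of order $\sqrt\eps$. For a general field $\zeta$ no coupling with the limit is given, and the natural questions are the classical ones: is there a Berry--Esseen bound, and is there an Edgeworth expansion? This article answers both. We use the following assumptions.

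\begin{assumption}\label{a:field}
The field $\zeta$ on $\R^2$ is continuous, stationary and centred, and $\sup_{|z|\le1}|\zeta(z)|$ has moments of all orders. Its covariance has integral $1$. Its restrictions to any two sets at distance at least $1$ are independent.
\end{assumption}

\begin{assumption}\label{a:per}
The field $\zeta^{(\eps)}$ on $\R\times(\R/\eps^{-1}\mathbb Z)$ is continuous and stationary and has the same independence property. For small $\eps$, it has the same law as $\zeta$ on the strip $|x|\le1/(4\eps)$.
\end{assumption}

Assumption~\ref{a:field} follows from Assumptions~1.1 and~1.2 of \cite{HS}. Assumption~\ref{a:per} asks for exact agreement on a strip, where \cite[Assumption~2.1]{HS} asks for approximate agreement. Some such change is needed, since the latter allows one to multiply the field by $1+\eps^2\sin(1/\eps)$.

We call $\zeta^{(\eps)}$ a \emph{block factor} if the cylinder can be partitioned into cells of diameter at most $1$, carrying independent random variables, so that $\zeta^{(\eps)}(z)$ is a function of the variables in the cells within distance $1$ of $z$. The Poisson examples of \cite{HS} with their natural periodisation, and nonlinear functions of them, are block factors and satisfy Assumption~\ref{a:per}.

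Fix distinct points $z_a=(T_a,x_a)\in(0,T]\times S^1$, $a=1,\dots,d$, and an initial condition $h_0$ for \eqref{e:model}. Set $\bh_\eps=(h_\eps(z_a))_{a\le d}$, with the velocities \eqref{e:vel} below. A \emph{box} is a product of intervals, possibly unbounded.

\begin{theorem}\label{t:main}
Let Assumptions~\ref{a:field} and~\ref{a:per} hold and let $h_0$ be smooth. There are integers $l_k\ge0$, with $l_0=l_1=0$, and Schwartz functions $f_{k,l}$ on $\R^d$ such that the functions
\[
f^N_\eps=\sum_{k=0}^N\sum_{l=0}^{l_k}\eps^{k/2}(\log\eps)^l f_{k,l}
\]
have the following properties for every $\kappa>0$.
\begin{itemize}
\item[(a)] For every $N$ and every $\Phi\in C_c^\infty(\R^d)$,
\[
\E\Phi(\bh_\eps)=\int\Phi f_\eps^N+O\big(\eps^{(N+1)/2-\kappa}\big).
\]
\item[(b)] For $N\le2$, and for every $N$ if the fields $\zeta^{(\eps)}$ are block factors,
\[
\sup_{B\ \mathrm{box}}\Big|\Prob(\bh_\eps\in B)-\int_Bf^N_\eps\Big|=O\big(\eps^{(N+1)/2-\kappa}\big).
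\]
\end{itemize}
\end{theorem}

The first two terms require no smoothness of $h_0$. Let $\kappa_n$ be the $n$th cumulant function of $\zeta$, let $p_t$ be the heat kernel of $\partial_x^2$, and set
\begin{equation}\label{e:s}
\mathfrak s=\int_{\R^4}p_{|t|}(x)\,\kappa_3\big(0,(t,x),z\big)\,dt\,dx\,dz .
\end{equation}
Let $h^\vartheta$ be the Hopf--Cole solution of \eqref{e:KPZ}, started from $h_0$, with the noise multiplied by $\sqrt{1+\vartheta\lambda\mathfrak s}$.

\begin{theorem}\label{t:BE}
Let Assumptions~\ref{a:field} and~\ref{a:per} hold and let $h_0$ be continuous. Then (a) and (b) hold with $N=1$. The function $f_{0,0}$ is the density of $(h^0(z_a))_{a\le d}$ and, with the constants $v_3,\gamma_5$ of \eqref{e:cv},
\[
\int\Phi f_{1,0}=\frac{d}{d\vartheta}\Big|_{\vartheta=0}\E\,\Phi\Big(\big(h^\vartheta(T_a,x_a+\vartheta\lambda^3v_3T_a)+\vartheta\lambda^4\gamma_5T_a\big)_{a\le d}\Big).
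\]
In particular, the Kolmogorov distance between $\bh_\eps$ and its limit is $O(\sqrt\eps)$. If $\mathfrak s\ne0$, $h_0=0$ and $d=1$, this distance is at least $c\sqrt\eps$ for small $\eps$, even after an arbitrary $\eps$-dependent recentring of $\bh_\eps$.
\end{theorem}

One has $\mathfrak s>0$ for centred Poisson shot noise with a non-negative profile.

\begin{remark}
For sums of weakly dependent variables, expansions of distribution functions are usually proved under a conditional Cram\'er condition \cite{GH}. Here the nonlinearity takes its place. For block factors and smooth $h_0$, part (b) gives a local limit theorem at every polynomial scale: for each $M\ge1$, uniformly in $y$,
\[
\Prob\big(\bh_\eps\in y+[0,\eps^M]^d\big)=\eps^{Md}\big(f_{0,0}(y)+O(\sqrt\eps)\big).
\]
\end{remark}

\begin{remark}
Logarithms already appear for the linear equation. If $\lambda=0$ and $\int\kappa_3\ne0$, the third cumulant of $\tilde h_\eps(t,x)$ has order $\eps^{3/2}\int_{\eps^2}^t\|p_s\|_{L^3}^3ds\asymp\eps^{3/2}|\log\eps|$. We do not compute the $f_{k,l}$ for $k\ge2$. We also leave open whether (b) holds for $N>2$ without the block factor property.
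\end{remark}

\begin{proof}[Proof of Theorems~\ref{t:main} and~\ref{t:BE}]
We may truncate the field as in Section~\ref{s:conv}, and we may take $\kappa<1/4$. Let $\bZ_\eps=(e^{\lambda h_\eps(z_a)})_{a\le d}$ and
\[
\|F\|_{K,q}=\max_{|\alpha|\le K}\sup_{y\in\R^d}(1+|y|)^{-q}|\partial^\alpha F(y)| .
\]
For smooth $h_0$, Theorem~\ref{t:smooth} gives $K=K(N,\kappa)$ such that, for every $q$,
\begin{equation}\label{e:exp}
\E F(\bZ_\eps)=\sum_{k\le N}\sum_{l\le l_k}\eps^{k/2}(\log\eps)^lA_{k,l}(F)+O\big(\eps^{(N+1)/2-\kappa}\|F\|_{K,q}\big),
\end{equation}
where the $A_{k,l}$ are linear and bounded for $\|\cdot\|_{K,q}$. For continuous $h_0$, Corollary~\ref{c:first} gives \eqref{e:exp} with $N=1$, $l_0=l_1=0$ and the coefficients described in Theorem~\ref{t:BE}. Asymptotic expansions are unique, so the two agree when both apply.

Put $\hat g_{k,l}(\theta)=A_{k,l}(e^{i\theta\cdot})$. Given $M\ge1$ and a large $\theta$, use \eqref{e:exp} for $\eps\in[\frac12|\theta|^{-M},|\theta|^{-M}]$. By Proposition~\ref{p:high}, the left side is smaller than any power of $\eps$. The functions $\eps^{k/2}(\log\eps)^l$ are linearly independent on $[\frac12,1]$, so rescaling gives $|\hat g_{k,l}(\theta)|\lesssim|\theta|^{K-M/4}$. Thus $\hat g_{k,l}$ decays rapidly. Taking $F(y)=y^\alpha e^{i\theta\cdot y}$ shows that its derivatives grow at most polynomially, so by interpolation it is a Schwartz function.

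It follows that $A_{k,l}(F)=\int Fg_{k,l}$ for a Schwartz function $g_{k,l}$. This function vanishes outside $(0,\infty)^d$ because $\bZ_\eps$ is positive. Its push-forward $f_{k,l}$ under $\lambda^{-1}\log$ is therefore again a Schwartz function, and (a) follows.

For (b), let $\mu$ be the law of $\bZ_\eps$ and let $\nu=\sum_{k\le N,\,l}\eps^{k/2}(\log\eps)^lg_{k,l}$. Put $\Lambda=\eps^{\kappa-(N+1)/2}$. Let $\varrho_\Lambda(y)=\Lambda^d\varrho(\Lambda y)$, where $\varrho$ is a Schwartz probability density with Fourier transform supported in the unit ball. Use \eqref{e:exp} for $|\theta|\le\eps^{-\kappa/(K+d)}$ and Proposition~\ref{p:high} for the remaining $|\theta|\le\Lambda$. Fourier inversion gives
\[
\|(\mu-\nu)*\varrho_\Lambda\|_\infty\lesssim\eps^{(N+1)/2-2\kappa}.
\]
Outside the ball of radius $\eps^{-\kappa/d}$, both smoothed measures have mass smaller than any power of $\eps$. Their total variation distance is thus $O(\eps^{(N+1)/2-3\kappa})$. To remove the smoothing, enlarge or shrink a box by $\eps^{-\kappa}/\Lambda$, which changes its $\nu$-measure by $O(\eps^{-\kappa}/\Lambda)$. Since $\lambda^{-1}\log$ maps boxes to boxes and $\kappa$ is arbitrary, (b) follows.

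Finally, let $h_0=0$, $d=1$ and $\mathfrak s\neq0$. By the Wiener chaos expansion, the ratio $\E e^{2\lambda h^\vartheta}/(\E e^{\lambda h^\vartheta})^2$ is a power series in $1+\vartheta\lambda\mathfrak s$ with positive coefficients. Its derivative at $\vartheta=0$ is therefore non-zero. The ratio is unchanged by horizontal and vertical shifts, so $f_{1,0}$ is not a multiple of $f_{0,0}'$. By (b) with $N=1$, the Kolmogorov distance after a shift by $b$ is then at least $c\min(1,|b|+\sqrt\eps)$.
\end{proof}

\subsection*{Structure of the article}

Section~\ref{s:frame} fixes the notation. Section~\ref{s:ren} defines the renormalisation constants using Boolean cumulants, a classical tool for $1$-dependent sums \cite{Hei}. Section~\ref{s:apriori} bounds the propagator of the Hopf--Cole transformed equation.

Section~\ref{s:general} proves \eqref{e:exp}. We cut time into steps of length $\tau=\eps^a$ and show that, up to any power of $\tau$, the law of the solution is a polynomial in finitely many Feynman integrals. Comparing flows through their moments over short steps is an idea of Tsai \cite{Tsai}, used for the present problem by Parekh \cite{Par}. The cumulant identity that we need is of the type in \cite{Bar,RR}. The Feynman integrals are expanded using Hepp sectors \cite{Hepp}, and the result has the form predicted for lattice field theories by Symanzik \cite{Sym}.

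Section~\ref{s:high} bounds the characteristic function at high frequencies. It uses Weyl differencing, in the spirit of \cite{Got,Ber}.

\section{Framework}\label{s:frame}

\subsection{Conventions}\label{s:conv}

Throughout, $\eps$ is small and $\|\cdot\|_p$ is the norm of $L^p(\Omega)$. A quantity is \emph{negligible} if it is $O(\eps^M)$ in every $L^p$ for every $M$. An event is negligible if its probability is. We write $X\prec b$, or $X=O_\prec(b)$, if $\|X\|_p\lesssim\eps^{-\kappa}b$ for all $p$ and all $\kappa>0$.

Let $P_t$ be the heat semigroup, with kernel $p_t$ on the line or the circle. We write $G_t=p_{Ct}$ for a constant $C$ that may increase from line to line. The same letters denote tensor powers of these kernels. Inequalities between operators refer to their kernels.

Clip $\zeta^{(\eps)}$ at $\pm\eps^{-1/10}$ and subtract the mean of the result. Off a negligible event, this changes $h_\eps$ on $[0,T]\times S^1$ by a negligible amount. It changes the cumulants of the field negligibly, and it preserves stationarity, finite dependence and the block factor property. From now on we work with the clipped field and denote it simply by $\zeta$.

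\subsection{The Hopf--Cole transform}

We call the variables of \eqref{e:model} \emph{macroscopic} and the variables $(t/\eps^2,x/\eps)$ \emph{microscopic}. In microscopic variables, let $U(t,s)$ be the propagator of
\[
\partial_tu=\partial_x^2u+Vu,\qquad V=\beta\zeta-\gamma_2\beta^2-\gamma_3\beta^3-\gamma_4\beta^4,
\]
with the constants $\gamma_k$ of Section~\ref{s:values}. We use the same letter in macroscopic variables, and we state in each section which are meant.

The relevant coupling is $\beta=\lambda\sqrt\eps$. In Sections~\ref{s:ren} and~\ref{s:kernel} we allow more generally
\begin{equation}\label{e:delta}
\beta\in\mathbb C,\qquad|\beta|^2\lesssim\delta,\qquad\eps\le\delta\le\eps^{7/8},
\end{equation}
and microscopic times of order at most $\delta^{-2}$. In all cases $|V|\le\eps^{1/4}$.

In macroscopic variables, set $Z(t)=U(t,0)Z_0$ with $Z_0=e^{\lambda h_0}$. We rename $x_a-v_hT_a$ as $x_a$, so that $\bZ_\eps=(Z(T_a,x_a))_{a\le d}$. For small $\vartheta$, let $\bar U^\vartheta$ be the propagator of
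\begin{equation}\label{e:SHE}
dZ=\big(\partial_x^2+(v_h+\vartheta\lambda^3v_3)\partial_x+\vartheta\lambda^5\gamma_5\big)Z\,dt+\lambda\sqrt{1+\vartheta\lambda\mathfrak s}\;Z\,dW,
\end{equation}
with $W$ independent of $\zeta$. Define $\bar\bZ^\vartheta$ from $\bar U^\vartheta$ as $\bZ_\eps$ is defined from $U$.

We use two standard facts about \eqref{e:SHE}; see \cite{Wal,BC}. First, for $t\le T$, the kernel is twice continuously differentiable in $\vartheta$ in every $L^p$, and
\begin{equation}\label{e:SHEbd}
\|\bar U^\vartheta(t,0)-P_t\|_p\lesssim t^{1/4}G_t,\qquad\|\partial_\vartheta^j\bar U^\vartheta(t,0)\|_p\lesssim G_t\quad(j\le2).
\end{equation}
This follows from the mild formulation by the inequalities of Burkholder and Gronwall, because the $\vartheta$-derivatives of the deterministic propagator have Gaussian bounds. Second, by It\^o's formula, $\E\,\bar U^\vartheta(t,0)^{\otimes n}$ satisfies the Duhamel equation with potential $\lambda^2(1+\vartheta\lambda\mathfrak s)\sum_{a<b}\delta_{ab}$. Here $\delta_{ab}$ is the Dirac mass in the difference of the $a$th and $b$th variables.

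\section{Renormalisation}\label{s:ren}

This section uses microscopic variables.

\subsection{Boolean cumulants}

For random variables $Y_1,\dots,Y_k$, set $\E_b(Y_1,\dots,Y_k)=\E[Y_1QY_2Q\cdots QY_k]$, where $Q=1-\E$ acts on everything to its right. Inserting $1=\E+Q$ between consecutive factors gives
\begin{equation}\label{e:bool}
\E[Y_1\cdots Y_N]=\sum_\pi\prod_{J\in\pi}\E_b\big((Y_j)_{j\in J}\big),
\end{equation}
where $\pi$ runs over the partitions of $\{1,\dots,N\}$ into intervals.

Given $n$ continuous paths $w^a$, consider the Feynman--Kac weights
\[
Y_j=\exp\sum_{a\le n}\int_{j-1}^jV(-r,w^a_r)\,dr .
\]
The families $(Y_i)_{i<j}$ and $(Y_i)_{i>j}$ are independent for every $j$.

\begin{lemma}\label{l:bool}
For all $p,q\ge2$ and $A>0$, uniformly in $k$ and in the paths,
\[
\Big\|\prod_{j\le k}(Y_j-1)\Big\|_p\lesssim\delta^{(k\wedge q)/2}e^{-Ak},\qquad
|\E_b(Y_1,\dots,Y_k)-\one_{k=1}|\lesssim\delta^{((k\vee2)\wedge q)/2}e^{-Ak}.
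\]
The same holds if some paths are present for only part of the time, or if each path sees its own independent copy of $\zeta$.
\end{lemma}

\begin{proof}
We have $\|Y_j-1\|_p\lesssim\sqrt\delta$ and $|Y_j-1|\lesssim\eps^{1/4}$. Using the first estimate for $k\wedge q$ factors and the second for the others gives the first bound. Since $\zeta$ is centred, $\E Y_1=1+O(\delta)$.

For $k\ge2$, the Boolean cumulant vanishes if one entry is replaced by a constant. This is clear for the first and the last entry. For an inner entry it follows from the independence of the entries on either side. We may therefore replace every $Y_j$ by $Y_j-1$ and argue as before, since $Q$ has norm at most $2$ on every $L^p$.
\end{proof}

Let $\mathbb E_{\mathbf x}$ be the expectation over independent Brownian paths $\mathbf w=(w^a)_{a\le n}$, with generator $\partial_x^2$, started from $\mathbf x$. Define
\[
M_N=\E\,U(N,0)^{\otimes n},\qquad B_kf(\mathbf x)=\mathbb E_{\mathbf x}\big[\E_b(Y_1,\dots,Y_k)f(\mathbf w_k)\big].
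\]
By \eqref{e:bool}, stationarity and the Markov property,
\begin{equation}\label{e:renew}
M_0=1,\qquad M_N=\sum_{k=1}^NB_kM_{N-k}.
\end{equation}
Below, $*$ denotes convolution of sequences of operators.

\subsection{Values of the constants}\label{s:values}

Let $n=1$ and write $m_N=M_N$. On the line, $B_kf(x)=\int b_k(y)f(x+y)\,dy$ for some kernel $b_k$. Define small numbers $c$ and $v$ by
\begin{equation}\label{e:defcv}
\sum_ke^{-ck}\int b_k(y)\,dy=1,\qquad\sum_ke^{-ck}\int(y-vk)\,b_k(y)\,dy=0 .
\end{equation}
By Lemma~\ref{l:bool} and the contraction principle, the first equation has a unique solution $c=O(\delta)$. The second equation is linear in $v$.

Consider first the potential $V=\beta\zeta$. The terms with $k\ge6$ are $O(\delta^3)$. The others have Taylor expansions in $\beta$ with no linear term. Up to negligible errors, their coefficients are integrals of the $\kappa_j$ against heat kernels and do not depend on $\eps$. Hence there are constants $\gamma_k,v_k$ such that
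\begin{equation}\label{e:cv}
c=\sum_{k=2}^5\gamma_k\beta^k+O(\delta^3),\qquad v=v_2\beta^2+v_3\beta^3+O(\delta^2).
\end{equation}
Subtracting a constant from $V$ subtracts it from $c$ and leaves $v$ unchanged. For our actual potential we therefore have $c=\gamma_5\beta^5+O(\delta^3)$. The velocities in \eqref{e:frame} are
\begin{equation}\label{e:vel}
v_h=\lambda^2v_2,\qquad v_v^{(\eps)}=\lambda\gamma_2\eps^{-1}+\lambda^2\gamma_3\eps^{-1/2}+\lambda^3\gamma_4 .
\end{equation}
They agree with those of \cite{HS}, since at most one frame of this form gives the Hopf--Cole limit for all initial conditions.

\begin{lemma}\label{l:mean}
Let $\bar P_t=\exp t(\partial_x^2+v\partial_x+c)$. For $1\le N\lesssim\delta^{-2}$,
\[
|m_N-\bar P_N|\lesssim\delta|\log\delta|\,p_{2N},\qquad|\bar P_N-P_N|\lesssim\delta\sqrt N\,p_{2N}.
\]
\end{lemma}

\begin{proof}
It suffices to work on the line, where $\bar P_t(x,x')=e^{ct}p_t(x+vt-x')$. The second bound follows from $|v|\lesssim\delta$ and $|c|\lesssim\delta^{5/2}$.

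Write $B_k=\one_{k=1}\bar P_1+D_k$, so that $|D_k|\lesssim\delta e^{-Ak}p_{2k}$. The kernel of $\bar P_1$ alone satisfies \eqref{e:defcv}. Hence both sums in \eqref{e:defcv} vanish when $b_k$ is replaced by the kernel of $D_k$. Consider
\[
R_N=\bar P_N-\sum_{k\le N}B_k\bar P_{N-k}=-\sum_{k\le N}D_k\bar P_{N-k},\qquad N\ge1 .
\]
For a large constant $C$, the terms with $k\ge N/C$ contribute $O(\delta/N)p_{2N}$. In the other terms, expand
\[
\bar P_{N-k}(x+y,x')=e^{cN}e^{-ck}p_{N-k}\big(x+vN-x'+(y-vk)\big)
\]
around $p_N(x+vN-x')$. The constant term and the term linear in $y-vk$ cancel after summation over $k$, up to exponentially small tails. The remainder involves two space derivatives or one time derivative of the heat kernel. Thus $|R_N|\lesssim\delta N^{-1}p_{2N}$.

By \eqref{e:renew}, $m=\bar P-m*R$. Since $\sum_{N\lesssim\delta^{-2}}\delta/N\lesssim\delta|\log\delta|$ is small, induction on $N$ gives $|m_N|\lesssim p_{2N}$. The first bound follows.
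\end{proof}

\section{A priori bounds}\label{s:apriori}

\subsection{Bounds on the propagator}\label{s:kernel}

\begin{proposition}\label{p:kernel}
In microscopic variables, under \eqref{e:delta} and for $0<t\lesssim\delta^{-2}$,
\begin{equation}\label{e:K1}
\|U(t,0)-P_t\|_p\lesssim(\delta^2t)^{1/4}p_{2t}.
\end{equation}
If $t$ is an integer, then also
\begin{equation}\label{e:K2}
U(t,0)=P_t+\beta\int_0^tP_{t-s}\,\zeta(s)\,P_s\,ds+O_\prec\big((\delta^2t)^{1/2}p_{2t}\big).
\end{equation}
\end{proposition}

For $\beta=\lambda\sqrt\eps$ we take $\delta=\eps$, and $\delta^2t$ is then the macroscopic time.

\begin{proof}
For $t\le1$, \eqref{e:K1} is immediate from the Feynman--Kac formula. By composition and H\"older's inequality, it suffices to treat integer times $N$.

Write $U(j,j-1)=P_1+H_j$ and $S_{j,k}=H_j\cdots H_{j-k+1}$, with $S_{j,0}=1$. Let $u_0$ be a Dirac mass, say at the origin, and let $u_j=U(j,0)u_0$. Put $\bar u_0=u_0$ and $\bar u_i=P_1u_{i-1}$. Expanding the product until the first factor $P_1$ appears gives
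\[
u_j=\sum_{k=0}^jS_{j,k}\bar u_{j-k}.
\]
The operator $S_{j,k}$ depends on the field during $[j-k,j]$, so it is independent of $\bar u_{j-k}$. Write $S_{j,k}=S_k+\Xi_{j,k}$ with $S_k=\E S_{j,k}$. Taking expectations gives $m=(1-zSP_1)^{-1}S$ for the generating series in $z$. Hence $(1-zSP_1)^{-1}=1+zmP_1$, and we obtain an equation of It\^o type:
\begin{equation}\label{e:mild}
u_N=m_Nu_0+\sum_{1\le k\le j\le N}\hat m_{N-j}\,\Xi_{j,k}\,\bar u_{j-k},\qquad\hat m_0=1,\quad\hat m_i=m_{i-1}P_1 .
\end{equation}
For fixed $k$, the terms with $j$ in one residue class modulo $k+1$ are martingale differences.

We next use the independence in space. We have $\Xi_{j,k}f(x)=\mathbb E_0[\Upsilon(x+w)f(x+w_k)]$, where $\Upsilon$ is a centred function of the field along the path. By Lemma~\ref{l:bool}, $\|\Upsilon\|_p\lesssim e_k:=\delta^{(k\wedge2)/2}e^{-k}$. For fixed $w$, the field $x\mapsto\Upsilon(x+w)$ has range of dependence $\ell=1+2\sup|w|$. Cut the circle into arcs of length comparable to $\ell$ and apply the Marcinkiewicz--Zygmund inequality to alternate arcs. This gives
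\[
\Big\|\int\varphi(x)\Upsilon(x+w)\,dx\Big\|_p\lesssim e_k\sqrt\ell\,\|\varphi\|_{L^2}.
\]
Average over $w$ and use Cauchy--Schwarz. For deterministic $\varphi$ and $f$ we get
\[
\|\langle\varphi,\Xi_{j,k}f\rangle\|_p^2\lesssim k\,e_k^2\,\langle|\varphi|^2,P_k|f|^2\rangle .
\]

Apply this in \eqref{e:mild}, conditionally on $\bar u_{j-k}$. For the terms with $j=N$ or $j\le k+1$, use instead the pointwise bound $\|\Xi_{j,k}\|_p\lesssim e_kp_k$. Since $p_{2t}^2\asymp t^{-1/2}p_t$, Lemma~\ref{l:mean} and Burkholder's inequality yield
\begin{equation}\label{e:gron}
\|u_N-m_Nu_0\|_p^2\lesssim\delta N^{-1/2}p_N+\delta\sum_{i=1}^{N-1}(N-i)^{-1/2}P_{N-i}\|u_i\|_p^2 .
\end{equation}
Thus $A_N=\sup_x\|u_N(x)\|_p^2/(N^{-1/2}p_N(x))$ satisfies
\[
A_N\lesssim1+\delta\sum_{i<N}\big(i^{-1/2}+(N-i)^{-1/2}\big)A_i .
\]
Multiplying by $e^{-C\delta^2N}$ with $C$ large shows that $A_N\lesssim1$. The right side of \eqref{e:gron} is then $O(\delta\sqrt N\,p_{2N}^2)$. Together with Lemma~\ref{l:mean}, this proves \eqref{e:K1}.

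For \eqref{e:K2}, make three changes in the sum in \eqref{e:mild}. Discard the terms with $k\ge2$, replace the weight in $\Xi_{j,1}$ by its linear part $\beta\int\zeta$, and replace $\bar u$ and $\hat m$ by heat kernels. Each error is a martingale sum of the same type. By \eqref{e:K1} and Lemmas~\ref{l:bool} and~\ref{l:mean}, it carries an additional factor $O((\delta^2N)^{1/4})$. Finally, replace $m_N$ by $P_N$ using Lemma~\ref{l:mean}.
\end{proof}

From here on $\beta=\lambda\sqrt\eps$, unless stated otherwise. The next proof is a variant of Mueller's positivity argument \cite{Mue}.

\begin{lemma}\label{l:neg}
In macroscopic variables, $\|1/Z(t,x)\|_p\lesssim1$ for $t\le T$ and every $p$.
\end{lemma}

\begin{proof}
With $r_k=2^{-k}(t-s)$, we have the telescoping sum
\[
U(t,s)1-1=\sum_{k\ge0}P_{r_{k+1}}\big(U(t-r_{k+1},t-r_k)-P_{r_{k+1}}\big)U(t-r_k,s)1 .
\]
The operator $P_r$ maps $L^q(S^1)$ to $L^\infty$ with norm $O(r^{-1/(2q)})$. So \eqref{e:K1} gives $\|\sup|U(t,s)1-1|\|_q\lesssim(t-s)^{1/8}$ for all $q\ge4$. Call $[s,t]$ \emph{bad} if $\inf U(t,s)1<1/2$. This has probability $O((t-s)^M)$ for every $M$. Intervals shorter than $2\eps^2$ are never bad, because $|V|\le\eps^{1/4}$.

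Starting from $[0,t]$, bisect bad intervals until none is left. If this takes $\mathcal N$ bisections, positivity of the kernels gives $U(t,0)1\ge2^{-\mathcal N-1}$. The minimal bisected intervals $I$ have disjoint interiors, and $\mathcal N\le\sum_I(1+j_I)$, where $j_I$ is the depth of $I$.

In a family of non-overlapping intervals of length at least $\eps^2$, alternate members are independent. By Cauchy--Schwarz, they are all bad with probability at most $\prod_I\Prob(I\text{ bad})^{1/2}$. Summing over such families of dyadic intervals gives
\[
\E\,2^{p\mathcal N}\le\prod_{I\text{ dyadic}}\big(1+2^{p(1+j_I)}\Prob(I\text{ bad})^{1/2}\big)\lesssim1 .\qedhere
\]
\end{proof}

\subsection{Comparison of moments}

\begin{proposition}\label{p:mom}
In macroscopic variables, let $[s_a,t_a]\subset[0,T]$, $a\le n$, be intervals any two of which coincide or have disjoint interiors. For $0\le\vartheta\le\sqrt\eps$,
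\[
\Big|\E\bigotimes_aU(t_a,s_a)-\E\bigotimes_a\bar U^\vartheta(t_a,s_a)\Big|\prec\big(\eps+|\vartheta-\sqrt\eps|\big)\bigotimes_aG_{t_a-s_a}.
\]
\end{proposition}

\begin{proof}
By \eqref{e:SHEbd}, we may take $\vartheta=\sqrt\eps$. We work in microscopic variables.

\emph{Reduction to one interval.} Let $t$ be a time that is interior to none of the intervals. Cut the time axis into unit pieces starting from $t$, and apply \eqref{e:bool} to the Feynman--Kac weights. The partitions in which no block straddles $t$ give the product of the expectations above and below $t$.

A straddling block of length $k$ carries a factor $O(\eps e^{-k})$, and the other blocks sum to the expectations above and below it. After averaging over the paths, \eqref{e:K1} bounds its contribution by $C\eps e^{-k}\bigotimes_aG_{t_a-s_a}$. There are at most $k$ such blocks, so the expectation factorises at $t$ up to the allowed error. For $\bar U^\vartheta$ it factorises exactly.

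On an interval of length $r\le1$, both moments equal $P_r+O(\eps)G_r$. It therefore remains to show that
\begin{equation}\label{e:MQ}
|M_N-\CQ_N|\prec\eps G_N
\end{equation}
for integer $N$, where $\CQ_t=\E\,\bar U^\vartheta(t,0)^{\otimes n}$.

\emph{The interaction.} Define $\tilde M_N=m_N^{\otimes n}$ and $\tilde B_k$ by giving each path an independent copy of $\zeta$. Let $\Sigma_k=B_k-\tilde B_k$. By \eqref{e:renew},
\begin{equation}\label{e:res}
M=\tilde M+\tilde M*\Sigma*M=\tilde M+M*\Sigma*\tilde M .
\end{equation}
Let $\chi(\mathbf x)=\sum_{a<b}e^{-|x_a-x_b|}$, with distances measured on the circle. Let $\chi'$ be the sum of $e^{-\operatorname{diam}}$ over triples of coordinates. The path weight of $\Sigma_k$ vanishes unless two paths come within distance $1$ of each other. So Lemma~\ref{l:bool} gives $|\Sigma_k|\lesssim\eps e^{-k}\chi G_k$.

Up to order $\beta^3$, \eqref{e:bool} is linear in the cumulants of $\zeta$. To that order, the path weights of the $\Sigma_k$ add up to
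\[
\sum_{j=2,3}\frac{\beta^j}{j!}\sum_{a_1,\dots,a_j\text{ not all equal}}\ \int_{\min r_i\in[0,1]}\kappa_j\big((-r_i,w^{a_i}_{r_i})_{i\le j}\big)\,d\mathbf r .
\]
Separating the terms with two and with three distinct labels, we find
\[
\sum_k\Sigma_k1(\mathbf x)=\sum_{a<b}\rho(x_a-x_b)+O(\eps^2\chi+\eps^{3/2}\chi'),\qquad|\rho(x)|\lesssim\eps e^{-|x|}.
\]
Integrating over $x_a-x_b$ frees the position of one of the two paths. The terms with $j=2$ then give $\beta^2\int\kappa_2=\beta^2$. Each of the six terms with $j=3$ gives $\beta^3\mathfrak s/6$. So $\int\rho$ equals $g:=\beta^2+\mathfrak s\beta^3$, up to a negligible error.

\emph{Comparison of the two equations.} Let $\bar P_t$ now be the $n$th tensor power of the deterministic propagator of \eqref{e:SHE}. By \eqref{e:cv} and Lemma~\ref{l:mean}, $|\tilde M_N-\bar P_N|\prec\eps G_N$. The Duhamel equation reads
\begin{equation}\label{e:duh}
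\CQ_t=\bar P_t+g\sum_{a<b}\int_0^t\bar P_{t-s}\,\delta_{ab}\,\CQ_s\,ds .
\end{equation}
At time $j$, a Brownian bridge of duration $j+s$ has density $O((j\wedge s)^{-1/2})$. Therefore
\begin{equation}\label{e:bridge}
G_j\chi G_s\lesssim(1+j\wedge s)^{-1/2}G_{j+s},\qquad G_j\chi'G_s\lesssim(1+j\wedge s)^{-1}G_{j+s},
\end{equation}
and $G_j\delta_{ab}G_s\lesssim(j\wedge s)^{-1/2}G_{j+s}$. Insert the H\"older bounds for the heat kernel into \eqref{e:duh}. For every $\alpha<1$, it follows that $\CQ_s(\mathbf x,\mathbf y)$ changes by $O((r/\sqrt s)^\alpha G_s)$ when $(s,\mathbf x)$ moves by a parabolic distance $r\le\sqrt s/2$.

Let $R=\CQ-\tilde M-\tilde M*\Sigma*\CQ$. With $s=N-j$, compare $\tilde M_j(\Sigma*\CQ)_s$ with the part of the integral in \eqref{e:duh} over $[s-1,s]$. The indices with $j\wedge s\le|\log\eps|^{10}$ contribute $O_\prec(\eps G_N)$ on both sides.

For the other indices, replace $\tilde M_j$ by $\bar P_j$, then $\Sigma_k\CQ_{s-k}$ by $(\Sigma_k1)\CQ_s$, and then $\rho$ by $g$ times a Dirac mass. Up to negligible errors, arguments move by at most $|\log\eps|^2$ in these replacements. By the regularity just noted and \eqref{e:bridge}, the error is
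\[
O_\prec\big(\eps(j\wedge s)^{-1}+\eps^2(j\wedge s)^{-1/2}\big)G_N .
\]
Summing over $j$ gives $|R_N|\prec\eps G_N$. By \eqref{e:res}, $\CQ-M=R+M*\Sigma*R$. Now \eqref{e:bridge} gives \eqref{e:MQ}.
\end{proof}

\section{General expansions}\label{s:general}

\subsection{Reduction to moments over short times}

We use macroscopic variables. Let $\eps^{1/4}\le\tau\le\eps^a$ for some fixed $a>0$. Choose a grid $0=t_0<\dots<t_m=T$, depending only on $\tau$, which contains the $T_a$ and has steps in $[\tau,2\tau]$.

Let $\Pi$ be the projection onto the Fourier modes $e_k$ with $|k|\le\tau^{-1/2}|\log\tau|$, and let $\Pi^\perp=1-\Pi$. The kernels of $\Pi$ and $\Pi^\perp$ have total variation $O(|\log\tau|)$, and $\Pi^\perp P_\tau$ is negligible. For an interval of indices $I=[i,j]$, set
\[
X_I=W_j\Pi^\perp W_{j-1}\cdots\Pi^\perp W_i,\qquad W_j=U(t_j,t_{j-1})-\Pi P_{t_j-t_{j-1}} .
\]
Define $X'_I$ in the same way from $\bar U^\vartheta$, where $0\le\vartheta\le\sqrt\eps$.

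Given any family $Y=(Y_I)$ of kernels, solve the recursion
\begin{equation}\label{e:rec}
u_0=Z_0,\qquad u_j=\Pi P_{t_j-t_{j-1}}u_{j-1}+\sum_{i\le j}Y_{[i,j]}\Pi_iu_{i-1},
\end{equation}
where $\Pi_1=1$ and $\Pi_i=\Pi$ for $i>1$. Let $\Psi(Y)$ be the value of $F$ at the vector with entries $u_j(x_a)$, $t_j=T_a$. Since $\Pi^\perp Z(t_j)=\Pi^\perp W_jZ(t_{j-1})$, the choice $Y=X$ gives $u_j=Z(t_j)$. Hence
\[
\Psi(X)=F(\bZ_\eps),\qquad\Psi(X')=F(\bar\bZ^\vartheta).
\]

Fix an integer $K$ and write $\E_c$ for the classical joint cumulant. For a random family $Y$, define the differential operator with constant coefficients
\[
\CK_Y=\sum_{n\ge1}\frac1{n!}\sum_{|I_1|+\dots+|I_n|\le K}\big\langle\E_c(Y_{I_1},\dots,Y_{I_n}),\,\partial_{I_1}\cdots\partial_{I_n}\big\rangle .
\]
For all the families used below, the cumulant vanishes unless $\bigcup_bI_b$ is an interval. So there are $O(m)$ terms, each involving at most $K$ consecutive steps.

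\begin{proposition}\label{p:interp}
There is $K'$, depending only on $K$, such that for every $q$ and every bounded $Z_0$,
\begin{equation}\label{e:interp}
\E F(\bZ_\eps)=\sum_{l=0}^K\frac1{l!}\E\big[\big((\CK_X-\CK_{X'})^l\Psi\big)(X')\big]+O\big(\tau^{K/5-1}\|F\|_{K',q}\big).
\end{equation}
The terms with $l\ge1$ are $O_\prec\big(\tau^{-1}(\eps+|\vartheta-\sqrt\eps|)\|F\|_{K',q}\big)$.
\end{proposition}

\begin{proof}
Normalise $\|F\|_{K',q}=1$ and put $\eta=\tau^{1/5}$.

\emph{Step 1: sizes.} By \eqref{e:K1} and \eqref{e:SHEbd}, $\|W_j\|_p\lesssim\tau^{1/4}(G_\tau+1)$ for both models. Let $\mathsf k_I$ be the kernel obtained from $X_I$ by replacing each $W_j$ by $G_\tau+1$ and each $\Pi^\perp$ by its total variation, normalised to have mass one. Alternate $W_j$ are independent, so the $L^p$ norm of a product of entries is at most the product of their $L^{2p}$ norms. For small $\eps$ this gives
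\begin{equation}\label{e:XI}
\|X_I\|_p+\|X_I'\|_p\le\eta^{|I|}\mathsf k_I .
\end{equation}

Say that a term $\langle b,\partial_{I_1}\cdots\partial_{I_n}\rangle$ has \emph{size} at most $S$ if $|b|\le S\,\mathsf k_{I_1}\otimes\dots\otimes\mathsf k_{I_n}$. The size of an operator is the sum of the sizes of its terms, and it is submultiplicative. By Proposition~\ref{p:mom}, $\CK_X-\CK_{X'}$ has size $O_\prec(m(\eps+|\vartheta-\sqrt\eps|))$. This is at most $\eta$.

\emph{Step 2: derivatives of $\Psi$.} Call $Y$ \emph{admissible} if there is an interval $J$ of bounded length with three properties. We have $Y_I=X_I$ for $I$ to the left of $J$, and $Y_I=X_I'$ for $I$ to the right of $J$. For $I$ meeting $J$, the kernel $Y_I$ is a combination of $X_I$ and $X_I'$ with deterministic coefficients in $[0,1]$.

The propagator $\mathsf T_{j,i}$ of \eqref{e:rec} is a sum over decompositions of $(i,j]$ into intervals. At most $|J|$ of these meet $J$. Once they are fixed, the remaining factors sum to a propagator of $X$ and a propagator of $X'$. Each of these is the identity or has the form $U(t_{j'},t_{i'})\Pi_{i'+1}$, respectively $\bar U^\vartheta(t_{j'},t_{i'})\Pi_{i'+1}$. By \eqref{e:XI} and H\"older's inequality, $\sup_x\int\|\mathsf T_{j,i}(x,dy)\|_p\prec1$ for admissible $Y$.

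A derivative of $\Psi$ is a bounded sum of terms. Each is a derivative of $F$ times a product of chains, in which the directions of differentiation alternate with operators $\mathsf T$ and $\Pi_i$. Consequently $\CE\Psi(Y)\prec S$ whenever $Y$ is admissible and $\CE$ has bounded order and size $S$. Each further derivative in a direction $X_I$ or $X_I'$ contributes a factor $O_\prec(\eta^{|I|})$. This proves the last claim of the proposition.

\emph{Step 3: a cumulant identity.} For $r\in[0,m]$, let
\[
Y^r_I=\sigma X_I+(1-\sigma)X_I',\qquad\sigma=1\wedge(r+1-\max I)_+,
\]
and write $\CK_r=\CK_{Y^r}$. Then $Y^0=X'$ and $Y^m=X$. Let $\Psi'=\CE\Psi$, where $\CE$ has bounded order and bounded size. We claim that, for non-integer $r$,
\begin{equation}\label{e:stein}
\frac d{dr}\E\Psi'(Y^r)=\E\big[(\dot\CK_r\Psi')(Y^r)\big]+O_\prec(\eta^{K+1}).
\end{equation}
Give the variable $Y_I$ the degree $|I|$. For a polynomial $\Psi'$ of degree at most $K$, the moment-cumulant formula says that $\E\Psi'(Y^r)=(e^{\CK_r}\Psi')(0)$. In that case \eqref{e:stein} holds with no error.

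In general, let $j=\lceil r\rceil$. Only the variables with $\max I=j$ depend on $r$, and $\dot\CK_r$ involves only intervals inside $[j-K,j+K]$. For $1\le b\le K+1$, let $N_b$ be the operation that sets to zero all variables whose interval contains $j-K-b$ or $j+K+b$. Write
\[
\Psi'=\sum_{b=1}^{K+1}N_b\prod_{b'<b}(1-N_{b'})\Psi'+\prod_{b=1}^{K+1}(1-N_b)\Psi' .
\]
By the fundamental theorem of calculus, the last term is an average of derivatives of $\Psi'$ at admissible points. The intervals of the directions together cover at least $K+1$ indices. By Step~2, this term contributes $O_\prec(\eta^{K+1})$ to both sides of \eqref{e:stein}.

The $b$th term depends only on the \emph{inner} variables, whose intervals lie strictly between $j-K-b$ and $j+K+b$, and on the \emph{outer} variables, whose intervals lie beyond these indices. The two families are independent, and the outer one does not depend on $r$. Condition on it, and expand in the inner variables around $0$ up to degree $K$. The polynomial part satisfies \eqref{e:stein} exactly.

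By Step~2, the remainder contributes $O_\prec(\eta^{K+1})$ to the left side. On the right side, a term of $\dot\CK_r$ of degree $k$ has size $O(\eta^k)$, and the corresponding derivative of the remainder vanishes to degree $K+1-k$. This proves \eqref{e:stein}.

\emph{Step 4: interpolation.} Apart from boundedly many terms near the index $r$, every term of $\CK_m-\CK_r$ either vanishes or is a term of $\CK_X-\CK_{X'}$. So $\CK_m-\CK_r$ and $\dot\CK_r$ have size $O(\eta)$. Let $\CE_r=\sum_{l\le K}(\CK_m-\CK_r)^l/l!$. All these operators commute, so
\[
\dot\CE_r+\dot\CK_r\CE_r=\dot\CK_r(\CK_m-\CK_r)^K/K!,
\]
which has size $O(\eta^{K+1})$. By \eqref{e:stein}, $\frac d{dr}\E[\CE_r\Psi(Y^r)]=O_\prec(\eta^{K+1})$. Integrating over $[0,m]$ gives \eqref{e:interp}.
\end{proof}

\begin{corollary}\label{c:first}
Let $h_0$ be continuous. For every $\kappa>0$ there is $K$ such that, for every $q$,
\[
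\E F(\bZ_\eps)=\E F(\bar\bZ^0)+\sqrt\eps\,\partial_\vartheta\E F(\bar\bZ^\vartheta)\big|_{\vartheta=0}+O\big(\eps^{1-\kappa}\|F\|_{K,q}\big).
\]
\end{corollary}

\begin{proof}
We may assume $\kappa<1/2$. Apply Proposition~\ref{p:interp} with $\vartheta=\sqrt\eps$, $\tau=\eps^{\kappa/2}$ and $K$ large. Then expand $\E F(\bar\bZ^\vartheta)$ in $\vartheta$ using \eqref{e:SHEbd}.
\end{proof}

\subsection{Expansion of the moments}

Let $\CV_N$ be the span of the functions $\eps^{k/2}(\log\eps)^l$ with $|k|\le N$ and $0\le l\le N$. We start with an elementary fact.

\begin{lemma}\label{l:mellin}
For $\varphi\in C^\infty([0,1]^{r+1})$ and $0<y\le1$, let
\[
\mathcal I(y)=\int_{u\in[0,1]^{r+1},\ u_1\cdots u_{r+1}=y}\varphi(u)\,\frac{du_1\cdots du_r}{u_1\cdots u_r}.
\]
For every integer $M\ge0$, $\mathcal I$ equals a linear combination of the functions $y^j(\log y)^l$, with $0\le j\le M$ and $l\le r$, plus $O(y^M\|\varphi\|_{C^{(r+1)(M+1)}})$.
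\end{lemma}

\begin{proof}
Apply Taylor's formula of degree $M$ in each variable. This writes $\varphi$ as a sum of terms, each a monomial in some of the variables times a function of the others that is bounded by $C\prod u_i^{M+1}$.

For such a term, $\mathcal I$ is a multiplicative convolution $\int_y^1\psi(y/w)\rho(w)\,dw/w$, or just $\psi$ or $\rho$ if one group of variables is empty. The monomials produce $\psi$, which is exactly a linear combination of the stated form. The other factor produces $\rho(w)=O(w^{M+1/2})$. Extending the integral to $(0,1]$ gives a linear combination of the stated form and costs $O(y^{M+1/2})$.
\end{proof}

A \emph{matrix element} is a random variable $\langle e_{k'},U(t_j,t_i)e_k\rangle$, or $(U(t_j,t_i)e_k)(x_a)$ with $t_j=T_a$. Here $e_k$ and $e_{k'}$ lie in the range of $\Pi$.

\begin{proposition}\label{p:diag}
For all $K$ and $M$ there is $N$ with the following property. Let $\tau$ be small, and consider the expectation of a product of at most $K$ matrix elements lying within $K$ consecutive steps. As a function of $\eps\in[\tau^4/4,\tau^4]$, it is within $O(\tau^M)$ of an element of $\CV_N$.
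\end{proposition}

\begin{proof}
Put $\delta=\eps/\sqrt\tau$ and pass to microscopic variables. The steps have lengths $\ell_j\delta^{-2}$ with $\ell_j\in[1,2]$. The Fourier modes have momenta $\delta\mathsf k$ with $|\mathsf k|\lesssim|\log\tau|$. Neither $\ell_j$ nor $\mathsf k$ depends on $\eps$.

\emph{Step 1: reduction to diagrams.} The expectation is an entire function of $\beta$. By Proposition~\ref{p:kernel} it is bounded on $|\beta|\le\sqrt\delta$. We evaluate it at $\beta=\lambda\tau^{1/4}\sqrt\delta$. By Cauchy's estimates, it equals its Taylor polynomial of degree $4M$ up to $O(\tau^M)$.

Compute this polynomial from the Dyson series, and express the moments of $\zeta$ through cumulants. We obtain a bounded number of products of connected diagrams, multiplied by powers of $\sqrt\eps$ with bounded coefficients.

A diagram consists of lines, each running between two grid times and carrying a time-ordered sequence of insertion points. Consecutive points on a line are joined by heat kernels. The insertions are grouped into blocks, each weighted by a cumulant. Each end of a line is either integrated against a plane wave or pinned at an observation point.

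Every diagram is bounded by a power of $1/\eps$. So, at negligible cost, we may replace the cumulants of the clipped field by the $\kappa_n$. The macroscopic duration is $O(\tau)$. Hence configurations that wind around the circle, or connect two distinct observation points, contribute $O(e^{-c/\tau})$. We may therefore work on the real line. By translation invariance we fix one vertex at the origin, namely the pinned one if there is one. This only produces a phase independent of $\eps$, or a factor $0$ or $1/\eps$.

It now suffices to show that each diagram has an expansion to any order in the functions $\delta^j(\log\delta)^l$, $j\in\mathbb Z$, with a remainder constant that is polynomial in $\mathsf k$.

\emph{Step 2: momentum representation.} Fix the order of all insertion times and grid times. Call a gap between consecutive times \emph{long} if it has length at least $1$. Fix also the lengths of the short gaps. They range over a bounded set, and all estimates below are uniform in them.

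By finite dependence, no block straddles a long gap. Cut all lines at both ends of each long gap. What remains are \emph{long edges}, each a heat kernel across one long gap, and connected \emph{clusters} of bounded duration.

Within a cluster, the heat kernels form a forest and the cumulants are bounded and of bounded range. So a cluster defines a translation invariant measure in the positions of its cut points and line ends. Modulo translations, this measure is finite and has Gaussian tails. Its Fourier transform is a momentum-conserving Dirac mass times a function all of whose derivatives are bounded.

The spatial integral therefore equals
\begin{equation}\label{e:momentum}
\int\mathsf a(\mathbf q,\delta\mathsf k)\exp\Big(-\sum_eg(e)\,q_e^2\Big)\,d\mathbf q .
\end{equation}
Here $e$ runs over the long edges, $g(e)$ is the length of the gap of $e$, and $\mathsf a$ is bounded with all its derivatives. The integral is over the affine space of momenta $\mathbf q=(q_e)$ that are conserved at each cluster, with sources linear in $\delta\mathsf k$.

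\emph{Step 3: sectors.} It remains to integrate over the long gaps. Those in step $j$ add up to $\ell_j\delta^{-2}$ minus a fixed constant. Using a smooth partition of unity in the variables $\delta^2g$, we may assume that one designated gap in each step has length at least $c\delta^{-2}$. Eliminate the designated gaps by means of the constraints. Split the domain of the other $r$ gaps into sectors
\[
g_0:=2\delta^{-2}\ge g_1\ge\dots\ge g_r\ge g_{r+1}:=1 .
\]
Set $u_i=\sqrt{g_i/g_{i-1}}\in[0,1]$, so that $u_1\cdots u_{r+1}=\delta/\sqrt2$. For every long gap $g$, the quantity $\delta^2g$ is a polynomial in $u$. So the cutoff is a smooth function of $u$.

Give level $0$ to the edges in designated gaps and level $i$ to the edges in the gap $g_i$. Choose coordinates on the affine space among the $q_e$, greedily in order of increasing level. Then each $q_e$ of level $i$ is a linear combination of $\delta\mathsf k$ and of coordinates of level at most $i$.

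For a coordinate of level $i$, substitute $q_e=\bar q_e/\sqrt{g_i}$. For every edge of level $i$, both $q_e$ and $\sqrt{g_i}\,q_e$ become polynomials in $(u,\bar q,\mathsf k)$. The Jacobian is a monomial in $u$. On the support of the cutoff, the sum in the exponent of \eqref{e:momentum} is at least $c|\bar q|^2$. Hence \eqref{e:momentum}, multiplied by the cutoff, is a smooth function of $u\in[0,1]^{r+1}$. Each of its derivatives is polynomially bounded in $\mathsf k$.

Finally, $dg_1\cdots dg_r$ equals $\delta^{-2r}$ times a monomial in $u$ times $du_1\cdots du_r/(u_1\cdots u_r)$. Lemma~\ref{l:mellin} gives the required expansion.
\end{proof}

\subsection{Removing the intermediate scale}

The expansions obtained so far have coefficients that depend on $\tau$. We remove this dependence by comparing neighbouring scales.

\begin{theorem}\label{t:smooth}
If $h_0$ is smooth, then \eqref{e:exp} holds for every $N$ and every $\kappa\in(0,1/2)$.
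\end{theorem}

\begin{proof}
Let $\alpha=(N+1)/2-\kappa$ and $\phi(\eps)=\E F(\bZ_\eps)$. Choose $K$ with $K/5-1\ge4\alpha$ and normalise $\|F\|_{K',q}=1$.

Fix a small $\tau$ and let $\eps\in[\tau^4/4,\tau^4]$. Since $Z_0$ is smooth, replacing it by $\Pi Z_0$ changes $\phi$ negligibly. After this replacement, $\Psi$ depends on $Y_I$ only through the Fourier coefficients of $\Pi Y_I\Pi$ and, if $I$ ends at time $T_a$, the values $(Y_I\Pi e_k)(x_a)$. For $Y=X$, these are polynomials of degree at most $|I|$ in matrix elements. This is seen by expanding $W_j$ and $\Pi^\perp=1-\Pi$.

Apply Proposition~\ref{p:interp} with $\vartheta=0$, so that $X'$ does not depend on $\eps$. The sum in \eqref{e:interp} is then a polynomial of bounded degree in the expectations of Proposition~\ref{p:diag}, which are bounded. Its coefficients do not depend on $\eps$, and their total size is at most $\tau^{-C}$ with $C=C(K)$. Take $M$ large in Proposition~\ref{p:diag} and set $\tau^4=2^{-j}$. We obtain a fixed space $\CV=\CV_{N'}$ and, for all $j\ge j_0$, elements $\phi_j\in\CV$ with
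\[
|\phi-\phi_j|\lesssim2^{-j\alpha}\qquad\text{on }[2^{-j-2},2^{-j}].
\]

Put $\psi_{j_0}=\phi_{j_0}$ and $\psi_j=\phi_j-\phi_{j-1}$ for $j>j_0$. Then $|\psi_j|\lesssim2^{-j\alpha}$ on $[2^{-j-1},2^{-j}]$. The space $\CV$ is finite-dimensional and invariant under dilations. So the coefficients of $\psi_j$ in the basis $(2^j\eps)^{k/2}(\log 2^j\eps)^l$ are $O(2^{-j\alpha})$.

Split $\psi_j=\psi_j^-+\psi_j^+$ according to whether $k/2<\alpha$ or $k/2>\alpha$. For some $c>0$,
\[
|\psi_j^-(\eps)|\lesssim\eps^\alpha(2^j\eps)^{-c}\quad\text{if }2^j\eps\ge1,\qquad
|\psi_j^+(\eps)|\lesssim\eps^\alpha(2^j\eps)^{c}\quad\text{if }2^j\eps\le1 .
\]
Thus $\phi_\infty=\sum_j\psi_j^-$ converges in $\CV$ and has bounded coefficients. For $\eps\in[2^{-i-1},2^{-i}]$,
\[
\phi_i-\phi_\infty=\sum_{j\le i}\psi_j^+-\sum_{j>i}\psi_j^-=O(\eps^\alpha).
\]
Hence $\phi=\phi_\infty+O(\eps^\alpha)$. Since $\phi$ is bounded, $\phi_\infty$ contains no negative powers of $\eps$. By uniqueness of asymptotic expansions, its coefficients are linear in $F$ and do not depend on $N$ or $\kappa$.
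\end{proof}

\section{Bounds on the characteristic function}\label{s:high}

This section uses macroscopic variables. The solution depends on the noise in $n$ small boxes, stacked in time, through a non-degenerate $n$-linear term. Taking $n$ large makes this term as small as any given power of $\eps$.

\begin{proposition}\label{p:high}
Let $\kappa\in(0,1/2)$ and $n\ge1$. Assume that $n=1$ or that the field is a block factor. Then $\E e^{i\theta\cdot\bZ_\eps}$ is negligible, uniformly over $\eps^{-\kappa}\le|\theta|\le\eps^{\kappa-1-n/2}$.
\end{proposition}

\begin{proof}
\emph{Step 1: scales.} We may assume that $|\theta_1|=\max_a|\theta_a|$. Put
\[
\rho=\eps^{\kappa/(n+2)},\qquad s=T_1-\rho,\qquad\mathsf w_0=\theta_1p_\rho(0)Z(s,x_1).
\]
By \eqref{e:K1} and Lemma~\ref{l:neg}, the events $\Omega_l=\{2^l\le Z(s,x_1)<2^{l+1}\}$ with $2^{|l|}\le\rho^{-1/8}$ cover all but a negligible event. There are $O(|\log\eps|)$ of them, so it suffices to bound $\E[\one_{\Omega_l}e^{i\theta\cdot\bZ_\eps}]$ for one such $l$.

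Let $c_0$ be a small constant. Choose a deterministic $\tau\in\eps^2\mathbb N$ such that
\begin{equation}\label{e:tau}
c_0\le|\mathsf w_0|\,\tau^{(n+2)/4}\le4c_0\qquad\text{on }\Omega_l .
\end{equation}
The range of $\theta$ ensures that this is possible and that $\eps^2\rho^{-2}\lesssim\tau\lesssim\rho^4$.

Let $s'=s+3n\tau$. Apart from terms determined by the field before time $s$, the quantity $\theta\cdot\bZ_\eps$ equals
\[
\iint\mathsf w(x,y)\,U(s',s;x,y)\,dx\,dy,\qquad\mathsf w(x,y)=\sum_{a:\,T_a\ge T_1}\theta_aU(T_a,s';x_a,x)\,Z(s,y).
\]
We have $\mathsf w\prec|\theta|\rho^{-1/2}$. For $x,y$ within $\sqrt\tau|\log\eps|^4$ of $x_1$, we claim that
\begin{equation}\label{e:weight}
\mathsf w(x,y)=\mathsf w_0+O_\prec\big(\rho^{1/4}\cdot|\theta|\rho^{-1/2}\big).
\end{equation}
Indeed, the terms with $a\ne1$ are $O_\prec(|\theta|)$, because the observation points are distinct. By \eqref{e:K1}, the kernel with $a=1$ is $p_\rho(0)(1+O_\prec(\rho^{1/4}))$. Comparing $Z(s)$ with $P_{\sqrt\tau}Z(s-\sqrt\tau)$ gives $Z(s,y)-Z(s,x_1)\prec\tau^{1/8}$.

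\emph{Step 2: columns.} Let $R=\sqrt\tau|\log\eps|^2$ and $m=\lceil M|\log\eps|\rceil$, with $M$ arbitrary. For $j\le m$ and $i\le n$, set $y_j=x_1+10jR$ and
\[
I_j=[y_j-2R,y_j+2R],\qquad Q_{ij}=\big(s+(3i-2)\tau,\,s+(3i-1)\tau\big)\times(y_j,y_j+\sqrt\tau).
\]
Let $Q_{ij}^-$ be the set of points at microscopic distance at least $3$ from the complement of $Q_{ij}$.

Let $U^{\rm loc}(x,y)$ be the contribution to $U(s',s;x,y)$ of the Feynman--Kac paths that stay within $R$ of $y$. Any other path is at distance at least $R/2$ from $y$ at some time in $s+\eps^2\mathbb N$, or oscillates by $R/2$ within a time $\eps^2$. The first possibility has negligible weight by \eqref{e:K1}, and the second by \eqref{e:K1} and $|V|\le1$. Up to a negligible error we therefore have
\[
\theta\cdot\bZ_\eps=\Theta_0+\sum_{j=1}^m\Theta_j,\qquad\Theta_j=\iint_{y\in I_j}\mathsf w\,U^{\rm loc}.
\]
The quantities $\Theta_0$, $\mathsf w$, $\mathsf w_0$ and $\Omega_l$ do not depend on the field within microscopic distance $1$ of any box. Likewise, $\Theta_j$ does not depend on the field near the boxes $Q_{ij'}$ with $j'\ne j$.

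Let $U_i=U(s+3i\tau,s+3(i-1)\tau)$. For a subset $A$ of the corresponding time slab, let $\mathsf L(A)$ be the linear term of \eqref{e:K2}, with the integral restricted to $A$. Then
\begin{equation}\label{e:lin}
U_i=P_{3\tau}+\mathsf L(\text{slab})+O_\prec(\sqrt\tau\,G_\tau).
\end{equation}
Finite dependence gives $\|\int\varphi\zeta_\eps\|_p\lesssim\|\varphi\|_{L^2}$. Hence $\mathsf L(Q_{ij})\prec\tau^{1/4}G_\tau$. A boundary layer of $Q_{ij}$ of bounded microscopic width has relative area $O(\eps/\sqrt\tau)=O(\rho)$. Its contribution to $\mathsf L$ is smaller by a factor $\rho^{1/2}$.

We will also use the following fact. If a centred random variable has variance of order $c_0^2$ and third absolute moment $O(c_0^3)$, with $c_0$ small, then its characteristic function at $1$ has modulus at most $1-c$, for some $c>0$.

\emph{Step 3: the case $n=1$.} Let
\[
L_j=\lambda\int_{Q_{1j}^-}\zeta_\eps,\qquad
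\Theta_j^0=\iint_{y\in I_j}\mathsf w\,\Big(P_{3\tau}+\mathsf L\big(\text{slab}\setminus{\textstyle\bigcup_{j'}}Q_{1j'}\big)\Big).
\]
The variable $\Theta_j^0$ depends only on the field outside the boxes. By \eqref{e:tau}--\eqref{e:lin},
\[
D_j:=e^{i(\Theta_j-\Theta_j^0)}-e^{i\mathsf w_0L_j}\prec2^{-l}\rho^{1/4}\le\rho^{1/8}.
\]
Expand $\prod_j(e^{i\mathsf w_0L_j}+D_j)$ as a sum over the set $S$ of indices for which $D_j$ is chosen. In each term, condition on the field outside $\bigcup_{j\notin S}Q_{1j}$. The variables $L_j$ with $j\notin S$ are independent of this field and of one another. All other factors are determined by it.

Since $\int\kappa_2=1$ and $\tau/\eps^2\to\infty$, the variable $\tau^{-3/4}L_j$ has variance of order one and bounded moments. By \eqref{e:tau}, each $j\notin S$ gives a factor of modulus at most $1-c$. Thus
\[
\Big|\E\,\one_{\Omega_l}e^{i\sum_{j\ge0}\Theta_j}\Big|\le\E\prod_{j=1}^m(1-c+|D_j|).
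\]
Off a negligible event, the product is at most $(1-c/2)^m$. It never exceeds $3^m$, which is polynomial in $1/\eps$. Since $M$ is arbitrary, the claim follows.

\emph{Step 4: block factors.} Let $\mathcal G$ be generated by the variables of the cells that are contained in no box. Given $\mathcal G$, the term $\Theta_0$ is fixed and $\Theta_1,\dots,\Theta_m$ are independent.

Fix $j$. Take an independent copy of the variables of the cells contained in $Q_{ij}$, and let $\Delta_i$ denote the difference between the values at the two copies. Applying Cauchy--Schwarz once for each $i$ gives
\begin{equation}\label{e:weyl}
\big|\E[e^{i\Theta_j}\,|\,\mathcal G]\big|^{2^n}\le\E\big[e^{i\Delta_1\cdots\Delta_n\Theta_j}\,\big|\,\mathcal G\big].
\end{equation}
The operation $\Delta_i$ affects only $U_i$, so
\[
\Delta_1\cdots\Delta_nU(s',s)=(\Delta_nU_n)\cdots(\Delta_1U_1).
\]
Every resampled field has the law of $\zeta$. So \eqref{e:lin} and the bound on boundary layers give $\Delta_iU_i=\Delta_i\mathsf L(Q_{ij}^-)+O_\prec(\rho^{1/2}\tau^{1/4}G_\tau)$. With \eqref{e:tau} and \eqref{e:weight}, this yields $\Delta_1\cdots\Delta_n\Theta_j=\mathsf w_0L_j+O_\prec(\rho^{1/8})$, where now
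\[
L_j=\lambda^n\int_{Q_{1j}^-\times\dots\times Q_{nj}^-}\prod_{i<n}p_{t_{i+1}-t_i}(x'_{i+1}-x'_i)\prod_{i\le n}\Delta_i\zeta_\eps(t_i,x'_i)\,dt_i\,dx'_i .
\]

The variable $L_j$ is independent of $\mathcal G$, and it is multilinear in $n$ independent centred fields. After the boxes are rescaled to unit size, its kernel is smooth and bounded above and below by positive constants. So $\tau^{-(n+2)/4}L_j$ is centred, has bounded moments, and has variance bounded below.

By \eqref{e:tau}, the right side of \eqref{e:weyl} is at most $1-c/2$ on $\Omega_l$, off a negligible event. Taking the product over $j$ bounds $|\E\,\one_{\Omega_l}e^{i\theta\cdot\bZ_\eps}|$ by $(1-c/2)^{m2^{-n}}$ plus a negligible term. Since $M$ is arbitrary, the proof is complete.
\end{proof}

\end{document}
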